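# A short elementary proof that biased polynomials are sums of few products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hatami proved that a biased polynomial of degree $d<p+4$ over $\mathbb F_p$, and in particular a biased quintic over any prime field, is a sum of boundedly many products plus a polynomial of lower degree. We give a short proof that uses only Chebyshev's inequality, a majority vote, root counting and the Leibniz rule. It works for all $d$ and $p$, so it also answers the two open problems stated in Hatami's paper. Its first half proves the Kaufman–Lovett theorem with a polylogarithmic bound in every characteristic.

## 1. Introduction

Let $p$ be a prime, $\mathbb F=\mathbb F_p$, $V=\mathbb F^n$ and $\omega=\exp(2\pi i/p)$. Every function $f:V\to\mathbb F$ is given by a unique *reduced* polynomial, one with all exponents less than $p$. The degree of $f$ is the degree of that polynomial, and constants have degree $0$. Put

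$$\operatorname{bias}(f)=\bigl|\mathbb E_{x\in V}\,\omega^{f(x)}\bigr|,\qquad D_vf(x)=f(x+v)-f(x).$$

We say that $f$ *is a function of* $P_1,\dots,P_N$ if $f=\Gamma(P_1,\dots,P_N)$ for some $\Gamma:\mathbb F^N\to\mathbb F$.

For $\deg g\le e$, the *strength* $\operatorname{str}_e(g)$ is the least $r\ge0$ such that

$$g=\sum_{j=1}^rG_jH_j+Q,\qquad G_j,H_j\text{ nonconstant},\quad \deg G_j+\deg H_j\le e,\quad \deg Q<e.$$

It is $\infty$ if there is no such expression. Hatami calls it the strong rank.

**Theorem 1.** *For every $d\ge1$ and $\delta>0$ there is a constant $c(d,\delta)$ such that, for every prime $p$ and every $n$, each $f:\mathbb F_p^n\to\mathbb F_p$ of degree $d$ with $\operatorname{bias}(f)\ge\delta$ satisfies $\operatorname{str}_d(f)\le c(d,\delta)$.*

### Previous results

Green and Tao [GT] proved, for $d<p$, that a biased polynomial is a function of boundedly many polynomials of lower degree. Kaufman and Lovett [KL] proved this for all $p$, using a strong regularity lemma with Ackermann-type bounds.

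Theorem 1 was proved for $d<p$ in [GT, BL], and for $d\le4$ by Haramaty and Shpilka [HS]. The widest range I know of is $d<p+4$, which is the main theorem of Hatami [H] and includes all quintics. His proof relies on:

- the Kaufman–Lovett theorem;
- the Bogolyubov–Chang lemma;
- the Tao–Ziegler regularity lemma for nonclassical polynomials [TZ];
- a result that eliminates nonclassical polynomials of degree $p$;
- the degree-preservation lemma of [BFHHL].

For $d<p$, good bounds follow from the comparison of partition rank with analytic rank. That comparison is polynomial by Janzer [J] and Milićević [M], quasi-linear by Moshkovitz and Zhu [MZ], and linear by Chen and Ye [CY]. The standard passage from these multilinear results to polynomials divides by $d!$. It therefore does not cover quintics over $\mathbb F_2$, $\mathbb F_3$ or $\mathbb F_5$.

### What is new

Sections 2–4 prove Theorem 1 without using any of the results above. There are two steps.

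1. **A biased $f$ is a function of a few polynomials of lower degree.** We estimate $f$ from its differences along a subspace. Adding three dimensions essentially squares the error probability, so the error falls doubly exponentially in the dimension. But a nonzero error is at least exponentially small in a polynomial of the dimension. So the error reaches zero.
2. **Every such function has bounded strength.** The dependence forces a product of leading forms to vanish modulo $(x_1^p,\dots,x_n^p)$. Differentiating a minimal vanishing product gives a short sum of products.

The proof needs no nonclassical polynomials, Gowers norms, sumset theorems or equidistribution theorems. To my knowledge, it also gives two new results.

- Theorem 1 has no restriction on $d$. The case $d=6$, $p=2$ answers Open Problem 1 of [H]. The theorem also answers Open Problem 2 there, which asks whether $\Gamma$ can be taken of degree $O_d(1)$: it can be taken quadratic.
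- Step 1 uses only $O_d\bigl((1+\log_p(1/\delta))^{d-1}\bigr)$ polynomials, in every characteristic.

Section 5 deduces Hatami's companion theorem on constant subspaces, again for all $d$ and $p$. As in [H], the final constant $c(d,\delta)$ is very large. I do not improve the known bounds on strength for $d<p$.

### Sources of ideas

The initial estimate in Step 1 is the Bogdanov–Viola lemma [BV], with pairwise independent samples. Majority amplification is classical. Differentiating a minimal relation is an idea I take from Erman, Sam and Snowden [ESS], who used it in their proof of the Ananyan–Hochster principle [AH] that forms of high strength behave like independent variables; see also [BDE]. The replacement argument in Proposition 5 is the usual termination argument for regularization, as in [GT]. The last paragraph of Section 5 follows Cohen and Tal [CT].

## 2. From bias to a function of few polynomials

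We use Warning's classical bound [W], and include its proof.

**Lemma 2.** *If a system of polynomial equations $g_i(x)=0$ on $V$ has a solution, then its solutions have density at least $p^{-D}$, where $D=\sum_i\deg g_i$.*

*Proof.* The indicator $\prod_i(1-g_i^{p-1})$ is a nonzero function of degree at most $(p-1)D$. Let $x_1^{a_1}\cdots x_n^{a_n}$ be the lexicographically largest monomial in its reduced form. Counting roots one variable at a time shows that it is nonzero with probability at least $\prod_j(1-a_j/p)$. Finally, $1-a/p\ge p^{-a/(p-1)}$ for $0\le a\le p-1$, because the right side is convex and equality holds at both ends. ∎

**Proposition 3.** *Let $f$ have degree $d\ge2$ and bias at least $p^{-s}$, where $s\ge1$ is an integer. Then $f$ is a function of $O_d(s^{d-1})$ polynomials of degree less than $d$.*

*Proof.* For a subspace $W\le V$, call $F:V\to\mathbb F$ a *$W$-estimator* if it is a function of the differences $D_wf$, $w\in W$. Let $\varepsilon_m$ be the minimum of $\Pr_x[F(x)\ne f(x)]$ over all $W$ of dimension at most $m$ and all $W$-estimators $F$. For $h_1,\dots,h_m\in V$ and $t\in\mathbb F^m$, write $t\cdot h=\sum_it_ih_i$.

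**(a) Starting: $\varepsilon_{2s+3}\le 1/(4p)$.**

Put $m=2s+3$ and $b=\mathbb E_x\,\omega^{f(x)}$. If $x,h_1,\dots,h_m$ are independent and uniform in $V$, then the $p^m$ points $x+t\cdot h$ are uniform and pairwise independent. So $\mathbb E_t\,\omega^{f(x+t\cdot h)}$ has mean $b$ and variance at most $p^{-m}$. Multiplying by $\omega^{-f(x)}$, we can therefore fix $h$ so that

$$T(x)=\mathbb E_t\,\omega^{D_{t\cdot h}f(x)}\qquad\text{satisfies}\qquad \mathbb E_x\bigl|T(x)-b\,\omega^{-f(x)}\bigr|^2\le p^{-m}.$$

Let $F(x)$ be the $a\in\mathbb F$ for which $b\,\omega^{-a}$ is nearest to $T(x)$, with ties broken by a fixed rule. This is an estimator for the span of the $h_i$.

The points $b\,\omega^{-a}$ are at least $2|b|\sin(\pi/p)\ge4p^{-s-1}$ apart. So $F(x)\ne f(x)$ forces $|T(x)-b\,\omega^{-f(x)}|\ge2p^{-s-1}$. By Chebyshev's inequality, this has probability at most $p^{2s+2-m}/4=1/(4p)$.

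**(b) Squaring: $\varepsilon_{m+3}\le3\varepsilon_m^2$ for every $m$.**

Let the $W$-estimator $F$ attain $\varepsilon_m$. For $v\in V$, put

$$F_v(x)=F(x+v)-D_vf(x).$$

This is a $(W+\mathbb Fv)$-estimator, because $D_wf(x+v)=D_{v+w}f(x)-D_vf(x)$. Moreover, $F_v(x)=f(x)$ exactly when $F(x+v)=f(x+v)$.

Let $F'(x)$ be the majority value among $F_{v_1}(x),F_{v_2}(x),F_{v_3}(x)$, or $0$ if all three differ. It is an estimator for $W+\operatorname{span}(v_1,v_2,v_3)$, and it errs only if at least two of the votes err. For independent uniform $x,v_1,v_2,v_3$, the three points $x+v_i$ are independent and uniform. So $F'$ errs with probability at most $3\varepsilon_m^2$, and some fixed choice of $v_1,v_2,v_3$ does at least as well.

**(c) A gap: for every $m$, either $\varepsilon_m=0$ or $\varepsilon_m\ge p^{-d(m+1)^{d-1}}$.**

Let the $W$-estimator $F$ attain $\varepsilon_m$, and let $h_1,\dots,h_m$ span $W$. Expand

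$$f(x+t\cdot h)=\sum_{|\alpha|\le d}t^\alpha f_\alpha(x),\qquad f_0=f,\quad \deg f_\alpha\le d-|\alpha|.\tag{1}$$

The $f_\alpha$ with $|\alpha|=d$ are constant. Hence every $D_wf$ with $w\in W$, and so $F$ itself, is a function of the $f_\alpha$ with $1\le|\alpha|\le d-1$.

If $F(x_0)\ne f(x_0)$, it follows that $F(x)\ne f(x)$ at every solution of the system

$$f_\alpha(x)=f_\alpha(x_0)\qquad(0\le|\alpha|\le d-1).$$

There are at most $(m+1)^{d-1}$ equations, each of degree at most $d$, and $x_0$ is a solution. Lemma 2 gives (c).

**Conclusion.** By (a), $3\varepsilon_{2s+3}\le1/p$. By (b), $3\varepsilon_{m+3}\le(3\varepsilon_m)^2$. Therefore

$$3\varepsilon_m\le p^{-2^j}\qquad\text{for } m=2s+3+3j.$$

For some $j=O_d(\log 2s)$ we have $2^j\ge d(m+1)^{d-1}$, and then (c) forces $\varepsilon_m=0$. So $f$ equals an estimator. As shown in (c), it is then a function of the $f_\alpha$ with $1\le|\alpha|\le d-1$. These have degree less than $d$, and there are at most $(m+1)^{d-1}=O_d(s^{d-1})$ of them. ∎

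## 3. From a function of few polynomials to a sum of few products

We compute with leading forms in the graded ring

$$A=\mathbb F[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p),$$

which has the reduced monomials as a basis. For a function $g$ of degree at most $e$, let $[g]_e\in A$ be the degree-$e$ part of its reduced polynomial. We need two facts.

First, if $\deg g\le e$ and $\deg g'\le e'$, then

$$[gg']_{e+e'}=[g]_e\,[g']_{e'}.\tag{2}$$

Indeed, a monomial divisible by some $x_j^p$ is zero in $A$, and as a function it reduces to a monomial of lower degree.

Second, the formal derivatives $\partial_j=\partial/\partial x_j$ are well defined on $A$, because $\partial_j(x_j^p)=0$. They satisfy the Leibniz rule.

**Lemma 4.** *Let $g_1,\dots,g_N$ be nonconstant polynomials of degree at most $d$, and suppose that $(g_1,\dots,g_N):V\to\mathbb F^N$ is not onto. Then for some $e\ge1$, some linear combination $g$ of the $g_i$ of degree $e$, with coefficients not all zero, has $\operatorname{str}_e(g)\le(pdN)^d$.*

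*Proof.* Write $\bar g_i=[g_i]_{\deg g_i}$. If the point $z\in\mathbb F^N$ is missed, then $\prod_i\bigl(1-(g_i-z_i)^{p-1}\bigr)$ is the zero function. By (2), $\prod_i\bar g_i^{\,p-1}=0$ in $A$. So we can choose a vanishing product

$$M=\prod_i\bar g_i^{\,a_i}=0,\qquad 0\le a_i\le p-1,$$

with $\sum_ia_i$ minimal. The $a_i$ are not all zero. Discard the $g_i$ with $a_i=0$, and renumber so that $g_1$ has the largest remaining degree, say $e$. Let $M_i$ be the product $M$ with one factor $\bar g_i$ removed.

By minimality, $M_1\ne0$. It is homogeneous of some degree $\ell<pdN$. Choose a monomial $x_{j_1}\cdots x_{j_\ell}$ occurring in $M_1$, with variables repeated according to their exponents, and put

$$\partial=\partial_{j_1}\cdots\partial_{j_\ell}.$$

This operator kills every other monomial of degree $\ell$. It sends the chosen one to a product of factorials of integers less than $p$. So $\partial M_1$ is a nonzero scalar. More generally, $\partial M_i$ is a scalar whenever $\deg g_i=e$.

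Now expand $\partial M=0$ by the Leibniz rule, distributing the $\ell$ derivatives among the $\sum_ia_i$ factors of $M$. Every nonzero term is a product of homogeneous factors whose degrees add up to $e$. There are two kinds of nonzero term.

- *One factor has degree $e$ and all the others are scalars.* By the maximality of $e$, that factor is an undifferentiated $\bar g_i$ of degree $e$. By the Leibniz rule for $\partial M_i$, these terms add up to
$$\sum_{i:\ \deg g_i=e}\lambda_i\,\bar g_i,\qquad\text{where }\lambda_i=a_i\,\partial M_i\in\mathbb F.$$
Here $\lambda_1\ne0$, because $0<a_1<p$.

- *Some factor has degree between $1$ and $e-1$.* That factor is obtained from some $\bar g_i$ by applying at most $d-1$ of the $\ell$ derivatives. So there are at most $N(\ell+1)^{d-1}\le(pdN)^d$ possibilities for it.

Choose one such factor in each term of the second kind, and group the terms by that factor. This gives an identity in $A$,

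$$\sum_{i:\ \deg g_i=e}\lambda_i\,\bar g_i=\sum_{j=1}^rG_jH_j,\qquad r\le(pdN)^d,$$

where $G_j$ and $H_j$ are nonzero and homogeneous, of positive degrees adding up to $e$.

Regard $G_j$ and $H_j$ as reduced polynomials, and put $g=\sum_{\deg g_i=e}\lambda_ig_i$. By (2), the function $Q=g-\sum_jG_jH_j$ has $[Q]_e=0$. Thus $\deg Q<e$, and $\operatorname{str}_e(g)\le r$. ∎

**Proposition 5.** *If $f$ has degree $d\ge2$ and is a function of $N$ polynomials of degree less than $d$, then $\operatorname{str}_d(f)$ is bounded in terms of $p$, $d$ and $N$.*

*Proof.* Fix $p$ and $d$, and let $f$ be a function of the list $P_1,\dots,P_N$. We always delete constants from the list. Its *type* is $(N_{d-1},\dots,N_1)$, where $N_e$ is the number of members of degree $e$. Types are well ordered lexicographically. We show by induction on the type that $\operatorname{str}_d(f)$ is bounded in terms of the type. This suffices, since lists of bounded length have only finitely many types.

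The map $(f,P_1,\dots,P_N)$ takes at most $p^N$ values, so it is not onto $\mathbb F^{N+1}$. Let $e$ and $g$ be given by Lemma 4, so that $\operatorname{str}_e(g)\le r:=(pd(N+1))^d$.

If $e=d$, then $g$ is a nonzero multiple of $f$, and $\operatorname{str}_d(f)\le r$.

If $e<d$, write $g=\sum_jG_jH_j+Q$ with at most $r$ products. Choose a $P_i$ with nonzero coefficient in $g$, and replace it in the list by $Q$ and all the $G_j$ and $H_j$. The new list determines $P_i$, so it still determines $f$. It has smaller type, because a member of degree $e$ was replaced by members of lower degree. It has length at most $N+2r$, so its type lies in a finite set that depends only on the old type. The induction hypothesis now bounds $\operatorname{str}_d(f)$. ∎

## 4. Proof of Theorem 1

A polynomial of degree $1$ has bias $0$, so assume $d\ge2$. Propositions 3 and 5 bound $\operatorname{str}_d(f)$ in terms of $d$, $\delta$ and $p$. It remains to see that only finitely many primes can occur for given $d$ and $\delta$.

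Let $\beta_d(p)$ be the supremum of the biases of nonconstant polynomials of degree at most $d$ over $\mathbb F_p$, in any number of variables. Thus $\beta_1(p)=0$.

Suppose $2\le\deg g\le d$. The vectors $v$ for which $D_vg$ is constant are closed under addition, so they form a subspace. It is a proper subspace, since otherwise $g-g(0)$ would be additive and hence linear. Since $\deg D_vg\le d-1$,

$$\operatorname{bias}(g)^2=\mathbb E_v\,\mathbb E_x\,\omega^{D_vg(x)}\le\frac1p+\beta_{d-1}(p).$$

By induction on $d$, we get $\beta_d(p)\to0$ as $p\to\infty$. So $\operatorname{bias}(f)\ge\delta$ implies $p\le p_0(d,\delta)$. Take $c(d,\delta)$ to be the largest of the bounds for these primes. ∎

## 5. Constant subspaces

Hatami's second structure theorem follows from Theorem 1 and Lemma 2.

**Corollary 6.** *Let $f:\mathbb F_p^n\to\mathbb F_p$ have degree $d\ge2$ and bias at least $\delta>0$, and put $k=\lfloor d/2\rfloor$. Then $f$ is constant on an affine subspace whose dimension $m$ satisfies*

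$$n\le m+O_{d,\delta}\bigl((m+1)^{k-1}\bigr).$$

*In particular, $m=\Omega_{d,\delta}\bigl(n^{1/\lfloor(d-2)/2\rfloor}\bigr)$ for $d\ge4$, and $m=\Omega_\delta(n)$ for quintics.*

*Proof.* Here "bounded" means bounded in terms of $d$ and $\delta$. By Section 4, $p$ is bounded. A *cell* is the common zero set of boundedly many polynomials $P_1,\dots,P_r$ of degree at most $k$.

We claim that for each $e=d,d-1,\dots,k$ there is a cell $Z$ such that:

- $f$ agrees on $Z$ with a polynomial $g$ of degree at most $e$;
- $|\mathbb E_x\,1_Z(x)\,\omega^{f(x)}|\ge\eta$, for some $\eta=\eta(e,d,\delta)>0$.

For $e=d$, take $Z=V$. Suppose the claim holds for some $e>k$. If $\deg g<e$, it already holds for $e-1$, so assume $\deg g=e$. Since $1_Z=\mathbb E_{\lambda\in\mathbb F^r}\,\omega^{\sum_i\lambda_iP_i}$, some polynomial $g+\sum_i\lambda_iP_i$ has bias at least $\eta$. It has degree $e$ and agrees with $f$ on $Z$. By Theorem 1 it equals $\sum_{j\le c}G_jH_j+Q$, with $c$ bounded. We may assume $\deg G_j\le\deg H_j$, so that $\deg G_j\le k$.

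Split $Z$ into at most $p^c$ cells according to the values $a_j$ of the $G_j$. One of them, $Z'$, satisfies $|\mathbb E\,1_{Z'}\,\omega^f|\ge\eta p^{-c}$. On $Z'$, the function $f$ agrees with $\sum_ja_jH_j+Q$, which has degree less than $e$. This proves the claim.

Take $e=k$. The cell $Z$ is nonempty, so pick $x_0\in Z$ and add the equation $g(x)=g(x_0)$. After translating $x_0$ to the origin, $f$ is constant on a cell $Z=\{P_1=\dots=P_r=0\}$ that contains $0$.

Let $W$ be a maximal linear subspace contained in $Z$, with basis $h_1,\dots,h_m$. Expand $P_i(x+t\cdot h)=\sum_{|\alpha|\le k}t^\alpha P_{i,\alpha}(x)$ as in (1), and consider the system

$$P_{i,\alpha}(ax)=P_{i,\alpha}(0)\qquad(1\le i\le r,\quad|\alpha|\le k-1,\quad a\in\mathbb F).$$

Every solution $x$ satisfies $P_i(ax+t\cdot h)=P_i(t\cdot h)=0$ for all $i$, $a$ and $t$. So $W+\mathbb Fx\subseteq Z$, and $x\in W$ by maximality. The system has at most $pr(m+1)^{k-1}$ equations, each of degree at most $k$, and $0$ is a solution. Lemma 2 gives

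$$p^{m-n}\ge p^{-kpr(m+1)^{k-1}},$$

which is the required inequality. ∎
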